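\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\bQ{\bar{\Q}}\def\G{\Gamma}\def\cX{\mathcal{X}}\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cH{\mathcal{H}}
\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}\def\be{\mathbf{e}}
\def\bm{\mathbf{m}}\def\bn{\mathbf{n}}
\def\bS{\mathbb{S}}\def\bL{\mathbb{L}}\def\bH{\mathbb{H}}
\def\sT{\mathsf{T}}\def\sS{\mathsf{S}}\def\ff{\mathfrak{f}}
\def\Gal{\operatorname{Gal}}\def\Cor{\operatorname{Cor}}
\def\Ind{\operatorname{Ind}}\def\Hom{\operatorname{Hom}}
\def\Sym{\operatorname{Sym}}\def\tr{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\title{Complex $L$-values and the dimension of Selmer varieties
for elliptic curves with complex multiplication}
\author{Claude}
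\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

One expects the finiteness of integral points on a hyperbolic curve to be governed by non-zero values of $L$-functions. The values easiest to control are those given by a convergent Euler product. We show that such values determine the dimensions of the Selmer varieties introduced by Kim in \cite{kim}.

Let $E/\Q$ be an elliptic curve with complex multiplication by $K$, and let $\cX$ be the complement of the origin in its minimal Weierstrass model. Let $S$ be a finite set of places containing $\infty$ and the bad primes, let $p\notin S$, and put $T=S\cup\{p\}$. As in \cite{kim}, we assume given a base point in $\cX(\Z_S)$. Kim constructs a quotient $W$ of the $\Q_p$-pro-unipotent fundamental group $U$. Its quotients $W_n$ by the descending central series give diagrams
$$\begin{array}{ccc}
\cX(\Z_S)&\hookrightarrow&\cX(\Z_p)\\
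\downarrow&&\downarrow\\
H^1_f(\G,W_n)&\rightarrow&H^1_f(\G_p,W_n).
\end{array}$$
Here $\G=\Gal(\bQ/\Q)$, $\G_v$ is a decomposition group at $v$, and the global Selmer variety classifies torsors unramified outside $T$ and crystalline at $p$. Put
$$r=\dim H^1_f(\G,V_pE),\qquad s=|S|.$$
For $p$ split in $K$, Kim proves that
\begin{equation}\label{ineq}
\dim H^1_f(\G,W_n)<\dim H^1_f(\G_p,W_n)
\end{equation}
when $n$ is large. He obtains the explicit range $n\geq r+s+1$ under the hypothesis that infinitely many specified values of two $p$-adic $L$-functions are all non-zero. The same hypothesis underlies the bounds for this curve in \cite{BCL}. Inequalities for sufficiently large $n$ have since been proved for curves with CM Jacobian by Coates and Kim \cite{CK}, and for pointed projective curves of genus at least two over $\Q$ by Zehavi \cite{Ze}, who also surveys the intervening work.

We remove the hypothesis and the condition on $p$, and find the exact range.

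\begin{thm}\label{main}
For every prime $p\notin S$ and every $n\geq2$,
$$\dim H^1_f(\G,W_n)=r+s+n-3,\qquad \dim H^1_f(\G_p,W_n)=2n-2.$$
Thus (\ref{ineq}) holds if and only if $n\geq r+s$.
\end{thm}

By \cite{kim2}, the Chabauty--Kim locus of $\cX$ is therefore finite in depth $r+s$. The theorem rests on a vanishing result that does not require complex multiplication. Write $\G_T$ for the largest quotient of $\G$ unramified outside $T$.

\begin{thm}\label{van}
Let $f$ be a cuspidal newform of weight $j+2\geq2$, of any level and character, and let $p$ be any prime. Let $V$ be the $p$-adic representation on which arithmetic Frobenius at a good prime $q$ has trace $a_q(f)$. Let $T$ be a finite set of places containing $\infty$, $p$ and the primes dividing the level. Then the localization maps
$$H^1(\G_T,V^*)\to\bigoplus_{v\in T}H^1(\G_v,V^*),\qquad
H^2(\G_T,V(1))\to\bigoplus_{v\in T}H^2(\G_v,V(1))$$
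are injective.
\end{thm}

The two assertions are equivalent by Poitou--Tate duality. They are predicted by the Bloch--Kato conjecture from $L(\bar f,j+2)\neq0$, the first value to the right of the critical range; see also \cite{Ja}. Kato's Euler system \cite{Ka} gives them provided that a certain $p$-adic class is non-zero, which was not known in general.

The proof runs as follows:
\begin{quote}
$L(\bar f,j+2)\neq0$ $\Rightarrow$ cup products of Heegner classes with elliptic units vanish $\Rightarrow$ control of $H^2$ $\Rightarrow$ the dimension of the Selmer variety.
\end{quote}
For the first step, we arrange the cup products in a generating series of genus two, after Kudla \cite{Ku} and Zhang \cite{Zh}. Borcherds' theorem controls only one component of this series, so the convergence theorem of \cite{BR} does not apply. We prove a substitute, using a quantitative Sturm bound in the manner of Pollack \cite{Po} together with an uncertainty principle. Andrianov's Dirichlet series \cite{An} then has a pole that contradicts the growth of a cusp form, unless the cup products vanish. The idea of constraining cup products through Eisenstein eigenvalues is familiar from Sharifi's work \cite{Sh}. The second step uses Kolyvagin's derivative \cite{Ko}.

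We do not prove the non-vanishing of the $p$-adic $L$-values in Kim's hypothesis. That concerns the localization at $p$ of classes built from elliptic units (see \cite{GI}), whereas we use only global non-vanishing. Also, the range in Theorem \ref{main} is optimal for $W$; for the full group $U$ one expects a smaller depth to suffice.

\medskip
Concerning notation: we fix $\bQ\subset\C$ and an isomorphism $\bQ_p\simeq\C$. From Section 2 on, representations have coefficients in $\bQ_p$, the letters $r,s,n$ are free for other uses, and $\be(x)=e^{2\pi ix}$.

\section{The quotient $W$ and its Selmer varieties}

Let $L$ be the Lie algebra of $U$, with scalars extended to $\bQ_p$. Its abelianization is a sum of two lines, on which $\Gal(\bQ/K)$ acts by characters $\chi$ and $\bar\chi$. If $I$ and $\bar I$ are their inverse images in $L$, the ideal defining $W$ in \cite[\S1]{kim} is $[I,I]\cap[\bar I,\bar I]$. In this form it is visibly $\G$-stable and defined over $\Q_p$, whether or not $p$ splits. The graded pieces $Z_n=\ker(W_n\to W_{n-1})$, computed there, are
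$$Z_1=V_pE,\qquad Z_2=\Q_p(1),\qquad
Z_n\otimes\bQ_p=\Ind_K^{\Q}(\chi^{n-2})(1)\quad(n\geq3).$$

\begin{lem}\label{red}
If $H^2(\G_T,Z_n)=0$ for all $n\geq3$, then Theorem \ref{main} holds.
\end{lem}

\noindent{\it Proof.}
No $Z_n$ has $\G_p$-invariants. Hence $H^1(\G_T,W_n)$ is a torsor under $H^1(\G_T,Z_n)$ over the zero locus of the obstruction map
$$H^1(\G_T,W_{n-1})\to H^2(\G_T,Z_n),$$
and similarly for $\G_p$ \cite{kim1}. By the identification of the local Selmer variety with $W_n^{DR}/F^0$ \cite{kim4}, the map $H^1_f(\G_p,W_n)\to H^1_f(\G_p,W_{n-1})$ is a torsor under $H^1_f(\G_p,Z_n)$. This last space has dimension $1$ for $n=1,2$. For $n\geq3$ it has dimension $2$ and equals $H^1(\G_p,Z_n)$, since both Hodge--Tate weights are positive and $H^2(\G_p,Z_n)=0$. This gives the local formula. It also shows that for $n\geq3$ every lift to $W_n$ of a crystalline $W_{n-1}$-torsor is crystalline.

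A class in $H^1_f(\G,W_1)$ lifts to $W_2$ locally everywhere: it is crystalline at $p$, and $H^1(\G_v,V_pE)=0$ for $v\neq p$. It therefore lifts globally, by the Hasse principle for the Brauer group. The Kummer class of $p$ spans $H^1(\G_p,\Q_p(1))/H^1_f$, so the lift can be made crystalline. Thus $H^1_f(\G,W_2)$ is a torsor over $H^1_f(\G,W_1)$ under $\Z_S^*\otimes\Q_p$, and has dimension $r+s-1$.

For $n\geq3$ there is no obstruction by assumption, and the Euler characteristic formula gives $\dim H^1(\G_T,Z_n)=\dim Z_n^-=1$. \hfill$\Box$

\section{Two families of classes on modular curves}

Fix $f,j,V,T$ as in Theorem \ref{van}. Recall that $V$ is odd and irreducible, and that the eigenvalues of a Frobenius $\varphi_q$, $q\notin T$, have absolute value $q^{(j+1)/2}$.

For $M\geq5$, let $Y(M)$ classify pairs $P=(A,\alpha)$ of an elliptic curve and a basis $\alpha$ of $A[M]$. Let $\jmath:Y(M)\to X(M)$ be the compactification, and let $\bS$ be the sheaf $\Sym^jV_pA\otimes\bQ_p$. By the cohomology of a variety over $\Q$, or of a number field, we mean the direct limit of the \'etale cohomology of its models over the rings $\Z[1/N]$. We write $\cH(\cdot)=\varinjlim_H H^1(H,\cdot)$, the limit being over number fields.

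The group $GL_2(\mathbb{A}_f)$ acts on the cohomology of the tower of modular curves. On classes of level $M$ we have, for primes $q\nmid pM$, the operators
$$(\sT_q\ba)(A,\alpha)=\sum_{|C|=q}\ba(A/C,\alpha),\qquad
(\sS_q\ba)(A,\alpha)=\ba(A/A[q],\alpha).$$
Here the quotient maps transport both $\alpha$ and $\bS$. For coefficients in a twist of $\bS^*$, the operator $\sS_q$ is $q^j$ times a diamond operator, and it equals $(-q)^j$ if $q\equiv-1\bmod M$. For twists of $\bS$, replace $j$ by $-j$.

Our first family is
$$\cA=\varinjlim_M H^1(X(M),\jmath_!(V\otimes\bS^*))
=\varinjlim_M\Hom_{\G}\big(V^*,H^1_c(Y(M)_{\bQ},\bS^*)\big).$$
The equality holds because the geometric $H^0_c$ vanishes. By the theory of Eichler, Shimura and Deligne \cite{De}, and the Manin--Drinfeld splitting, $\cA$ is the finite part of the cuspidal representation attached to $f$, suitably normalized. Its elements remain non-zero in the ordinary geometric cohomology, and
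\begin{equation}\label{heckea}
\sT_q=\tr(\varphi_q|V),\qquad q\sS_q=\det(\varphi_q|V)\qquad\text{on }\cA.
\end{equation}

The second family comes from Soul\'e's twisting construction \cite{So}. For $d>1$ prime to $6pM$, let $\theta_d$ be Kato's function on $A$ with divisor $d^2(0)-A[d]$. It is compatible with norms under isogenies of degree prime to $d$ \cite[\S1]{Ka}. For a non-zero section $t$ of $A[M]$ put
$$\bb(A,t)=M^{-j}\varprojlim_n\Cor\big(\theta_d(u)\otimes(Mu)^j\big)\in H^1(Y(M),\bS(1)).$$
The corestriction is from the covering $\{u:p^nu=t\}$, on which $Mu$ is a section of $A[p^n]$. Let $\cB$ be the span of the $GL_2(\mathbb{A}_f)$-translates of all these classes. For $C\subset A[q]$ with $q\nmid dpM$, norm compatibility gives $\bb(A/C,t)=\sum_{u\in C}\bb(A,t+u)$. Therefore
\begin{equation}\label{heckeb}
\sT_q=q+\sS_q\qquad\text{on }\cB.
\end{equation}
Whenever we choose a level $M$ for given classes, we take it divisible by $p$, and so divisible that (\ref{heckea}) and (\ref{heckeb}) hold for them at all $q\nmid M$.

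Absolute Frobenius acts trivially on \'etale cohomology. Hence, in any characteristic $q$ where the classes are defined,
\begin{equation}\label{cong}
\ba(A^{(q)},\alpha^{(q)})=\varphi_q\,\ba(A,\alpha),\qquad
\bb(A^{(q)},\alpha^{(q)})=q\,\bb(A,\alpha).
\end{equation}
Here $\bS$ is transported by the Frobenius isogeny, and $\varphi_q$ acts on the factor $V$ only. These identities also hold with integral coefficients.

Now let $F$ be an imaginary quadratic field with integers $\cO$ and finite ad\`eles $\hat F$. Let $P=(A,\alpha)$ be a point of infinite level with $\operatorname{End}(A)=\cO$, so that $\alpha$ embeds $\hat F^*$ in $GL_2(\mathbb{A}_f)$. Choose a primitive idempotent $\varepsilon$ of $F\otimes\bQ_p$, and use it to map $F\otimes\Q_p$ to $\bQ_p$. The operator $\Sym^j\varepsilon$ projects $\bS_P$ onto a line $\bL$. Evaluating at $P$ and projecting, we obtain maps
$$a:\cA\to\cH(V\otimes\bL^*),\qquad b:\cB\to\cH(\bL(1)).$$

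Suppose $\sigma\in G_F=\Gal(\bQ/F)$ induces the Artin symbol of $t\in\hat F^*$, suitably normalized. The main theorem of complex multiplication gives a unique quasi-isogeny $P^\sigma\to Pt$. The pairs $(\sigma,t)$ thereby act on $\bL$, through $t_p^j$, and on the targets of $a$ and $b$, and these maps are equivariant. So $\hat F^*$ acts smoothly on their images, with $z\in F^*$ acting by $z^{-j}$ and $z^j$ respectively. Since $\hat F^*/F^*$ is compact, the images are sums of eigenspaces.

To a locally constant character $\eta$ of $\hat F^*$ with $\eta(z)=z^j$ on $F^*$, attach the Galois character
$$\psi(\sigma)=t_p^j\,\eta(t)^{-1}.$$
We call such characters $\psi$ {\em admissible}. They agree with the Galois action on $\bL$ on an open subgroup. By inflation and restriction, the $\eta$-eigenspace of $b(\cB)$ is its intersection with $H^1(F,\psi(1))$, and the $\eta^{-1}$-eigenspace of $a(\cA)$ is its intersection with $H^1(F,V\otimes\psi^{-1})$.

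\section{Formal Fourier series of genus two}

This section is purely analytic. Let $Sp_4$ act on column vectors, with standard basis $e_1,\dots,e_4$, and on the Siegel half-space of matrices $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$, with scalar automorphy factor $J(\gamma,Z)$. Put
$$\bm(U)=\begin{pmatrix}U&0\\0&{}^tU^{-1}\end{pmatrix},\qquad
\bn(B)=\begin{pmatrix}1&B\\0&1\end{pmatrix}.$$
Let $\rho$ be a finite-dimensional unitary representation of $Sp_4(\Z)$, trivial on a congruence subgroup. Let $Q$ run over the positive definite forms
$$Q(u,v)=mu^2+ruv+nv^2,\qquad m,r,n\in M^{-1}\Z,$$
which we also regard as symmetric matrices. For each $Q$, let $C(Q)$ be a homogeneous polynomial of degree $j$ on $\C^2=\C e_1+\C e_2$, with values in the space of $\rho$. Consider the formal series and the transformation law
$$\Theta(Z,\ell)=\sum_QC(Q)(\ell)\,\be(\tr QZ),$$
\begin{equation}\label{law}
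\Theta(\gamma Z,\gamma\ell)=J(\gamma,Z)^2\rho(\gamma)\Theta(Z,\ell).
\end{equation}
We make two assumptions.
\begin{itemize}
\item[(a)] The law (\ref{law}) holds formally for all $\bm(U)$ and $\bn(B)$ in $Sp_4(\Z)$.
\item[(b)] For each $n$, the series $\phi_n(\tau,z)=\sum_{m,r}C(Q)(e_2)\be(m\tau+rz)$ converges absolutely and locally uniformly on $\bH\times\C$, and $\phi_n(\tau,z)\be(n\tau')$ satisfies (\ref{law}) for the stabilizer of $e_2$ in $Sp_4(\Z)$.
\end{itemize}
Write $\cO=\Z[\varpi]$ and identify $\Z^2$ with $\cO$ by the basis $1,\varpi$. Let $Q_0$ be the norm form and $R(z)$ the matrix of multiplication by $z$.

\begin{prop}\label{growth}
As $y\to0^+$, the expression
$$y^{2+j/2}\sum_{t>0}C(tQ_0)e^{-ty}$$
has a finite limit. The limit is fixed by $\rho(\bm(R(z)))$ for all $z\in\hat\cO^*$.
\end{prop}

We need two lemmas.

\begin{lem}\label{conv}
The series $\Theta$ converges absolutely and locally uniformly.
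\end{lem}

\noindent{\it Proof.}
For $\tau=x+iy$ and real $\alpha,\beta$ put
$$\Psi_n=\phi_n(\tau,\alpha\tau+\beta)\be(n\alpha^2\tau)
=\sum_{m,r}C(Q)(e_2)\,\be\big(Q(1,\alpha)\tau+r\beta\big).$$
By (b), $y|\Psi_n|$ is invariant under $SL_2(\Z)\ltimes\Z^2$. We have
$$Q(1,\alpha)=n(\alpha+r/2n)^2+\Delta,\qquad \Delta=\det Q/n\gg1/n.$$
Hence $B_n=\sup y|\Psi_n|$ is finite. Fourier inversion gives
\begin{equation}\label{inv}
|C(Q)(e_2)|\leq e^{2\pi yQ(1,\alpha)}\sup_{x,\beta}|\Psi_n|
\end{equation}
for all $y,\alpha$. Taking $\alpha=-r/2n$ and $y=(1+\Delta)^{-1}$, and using (a), we find
\begin{equation}\label{dir}
|C(Q)(\ell)|\ll(1+\det Q)B_{Q(\ell)}\qquad\text{for primitive }\ell\in\Z^2.
\end{equation}

Let $n$ be large. For $X\geq1$, at most $n^{O(1)}X^2$ pairs $(m,r)$ satisfy $Q(1,\alpha)\leq X$. Use (\ref{inv}) with $y=1/2$, and sum the series on $y\geq\sqrt3/2$. This gives
\begin{equation}\label{line}
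B_n\leq n^{O(1)}\sup\{|\Psi_n|:\ y=1/2,\ |x|\leq1/2,\ |\alpha|\leq1/2\}.
\end{equation}
Put $X=n^{1/5}$ and $B^*=\max_{n'\leq n-X}B_{n'}$. Call a quantity {\em small} if it is at most $n^{O(1)}(B^*+e^{-X}B_n)$. For $y\geq1/2$ and $|\alpha|\leq1/2$ we divide the terms of $\Psi_n$ into three groups.

The terms with $Q(1,\alpha)>X$ have small sum, by (\ref{inv}) with $y=1/4$.

Next suppose $Q(1,\alpha)\leq X$ and $|r|>n^{1/4}$. Then $\gamma=r/2n$ satisfies $n^{-3/4}/2<|\gamma|\leq2/3$. For each of the first $j+1$ odd primes $u$, let $v$ be the integer with $0<|v|<u$ nearest to $-u\gamma$. Then $|v+u\gamma|\leq\max(1/2,1-|\gamma|)$, so
$$Q(u,v)=n(v+u\gamma)^2+u^2\Delta\leq n-\tfrac12n^{1/4}+u^2X\leq n-X.$$
These $j+1$ vectors are primitive and pairwise independent, and they lie in a finite set depending only on $j$. Interpolation and (\ref{dir}) give $|C(Q)(e_2)|\leq n^{O(1)}B^*$. So this group also has small sum.

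The remaining terms have $Q(1,\alpha)\leq X$ and $|r|\leq n^{1/4}$. There are none unless $|\alpha|<n^{-1/3}$. Thus $\Psi_n$ is small when the distance $\|\alpha\|$ from $\alpha$ to $\Z$ is at least $n^{-1/3}$. Now let $y=1/2$ and $|x|\leq1/2$. The substitution $\tau\mapsto-1/\tau$ replaces $\alpha$ by $-\beta$ and moves $y$ into $[1,2]$. So $\Psi_n$ is also small when $\|\beta\|\geq n^{-1/3}$.

For fixed $\tau$ and $\alpha$, the third group is a trigonometric polynomial $h(\beta)$ of period $M$ with $O(n^{1/4})$ frequencies, and it is small for $\|\beta\|\geq n^{-1/3}$. By Cauchy--Schwarz and Parseval,
$$\sup|h|^2\ll n^{1/4}\int_0^M|h|^2\ll n^{1/4}\big(\text{small}^2+n^{-1/3}\sup|h|^2\big).$$
Hence $h$ is small everywhere. By (\ref{line}), $B_n$ is small, which means $B_n\leq n^{O(1)}B^*$.

Iterating, we get $\log(1+B_n)=O(n^{4/5}\log n)$. By (\ref{dir}) at $j+1$ fixed vectors, $|C(Q)|\leq e^{o(\tr Q)}$, and the lemma follows. \hfill$\Box$

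\medskip
The next lemma is a discrete analogue of results on horizontally polynomial functions \cite{AL}.

\begin{lem}\label{poly}
A function $G:\Q^4\to\C$ that is a polynomial of degree at most $j$ on every Lagrangian plane is a polynomial.
\end{lem}

\noindent{\it Proof.}
By interpolation it suffices to show that $G$ is a polynomial of bounded degree on each affine line $\ell_0+\Q\ell_1$. This is given when $\langle\ell_0,\ell_1\rangle=0$, so assume $\langle\ell_0,\ell_1\rangle=1$. Take a symplectic basis $\ell_2,\ell_3$ of the orthogonal complement, and put
$$g(a,b,c)=G(\ell_0+a\ell_2+b\ell_3+c\ell_1).$$
For $h\in\Q$ define operators by
$$Xg=g(a+h,b,c+hb),\quad Yg=g(a,b+1,c-a),\quad Zg=g(a,b,c-2h).$$
Then $Z$ commutes with $X$ and $Y$, and $XY=ZYX$. The orbits of $X$ and $Y$ are arithmetic progressions in Lagrangian planes. So $(X-1)^kg=(Y-1)^kg=0$ with $k=j+1$.

The first relation implies $(X-Z^i)^kY^ig=0$. The second expresses $g$ as a combination of $Yg,\dots,Y^kg$. Thus $g$ is killed by $\prod_{i=1}^k(X-Z^i)^k$. Being killed by $(X-1)^k$ too, it is killed by $\prod_{i=1}^k(1-Z^i)^{k^2}$, and so by $(1-Z^{k!})^{k^3}$. As $h$ is arbitrary, $g(0,0,c)$ is a polynomial of degree less than $k^3$. \hfill$\Box$

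\medskip
\noindent{\it Proof of Proposition \ref{growth}.}
The group $Sp_4(\Z)$ is transitive on primitive vectors. By (b), we may therefore use (\ref{law}) and homogeneity to define $\Theta(Z,\ell)$ for every non-zero $\ell\in\Q^4$, starting from $\ell=e_2$. By (a), this agrees with the given function on $\Q^2$. Since $Sp_4(\Z)$ is also transitive on Lagrangian planes, $\Theta(Z,\cdot)$ is a homogeneous polynomial of degree $j$ on each of them. By Lemma \ref{poly}, it is such a polynomial on $\Q^4$. (For $j=0$, use instead that any two non-zero vectors are orthogonal to a third.) Its coefficients are holomorphic in $Z$, and (\ref{law}) now holds for all $\gamma\in Sp_4(\Z)$ and $\ell\in\C^4$.

Write $\ell=(\xi+Z\eta,\eta)$ with $\xi,\eta\in\C^2$. The coordinates $\xi,\eta$ are unchanged by the $\bn(B)$, so there is an expansion
$$\Theta(Z,\ell)=\sum_Q\tilde C(Q)(\xi,\eta)\,\be(\tr QZ).$$
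By Koecher's principle only semi-definite $Q$ occur. We claim that $\tilde C(0)=0$. A rational $\ell$ with $\eta_2=0$ is moved into $\Q^2$ by the copy of $SL_2(\Z)$ acting on $e_1,e_3$. Hence $\Theta(Z,\ell)\to0$ as $\tau'\to i\infty$. For such $\ell$ the vector $\xi$ does not depend on $\tau'$, so $\tilde C(0)$ vanishes on the hyperplane $\eta_2=0$. Applying the $\bm(U)$, we see that it vanishes for every rational $\eta$. This proves the claim.

For $g\in Sp_4(\R)$ define a polynomial
$$G(g)(\ell)=J(g,i)^{-2}\Theta(g\cdot i,g\ell),$$
so that $G(\gamma g)=\rho(\gamma)G(g)$. Since $\tilde C(0)=0$, the function $G(\bn(B)\bm(\sqrt y)g_0)$ is bounded for $y\geq1$, all real $B$, and $g_0$ in a compact set.

Let $z\in F$ act on $\Q^4$ by $\operatorname{diag}(R(z),{}^tR(z))$. This action is self-adjoint, so its centralizer $\mathbf{G}$ in $Sp_4$ is $\operatorname{Res}_{F/\Q}SL_2$. It contains the $\bm(R(z))$. It also contains the $\bn(B)$ for $B$ in the plane $\tr Q_0B=0$, and these form a maximal unipotent subgroup.

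By reduction theory, $\mathbf{G}(\Z)\backslash\mathbf{G}(\R)$ is covered by finitely many rational translates of a Siegel set. Every element of $Sp_4(\Q)$ has the form $\gamma\bn(B)\bm(U)$ with $\gamma\in Sp_4(\Z)$. The preceding bound therefore shows that $G$ is bounded on $\mathbf{G}(\R)$.

Let $\G'=\mathbf{G}(\Z)\cap\ker\rho$. For $\ell\in\C^2$, the average of $G(\cdot)(\ell)$ over the closed horosphere $\{\bn(B)\bm(\sqrt y):\tr Q_0B=0\}$ in $\G'\backslash\mathbf{G}(\R)$ is
$$y^{2+j/2}\sum_{t>0}C(tQ_0)(\ell)\,e^{-2\pi ty\tr Q_0}.$$
As $y\to0$ these horospheres become equidistributed, a standard consequence of mixing \cite[\S2]{KM}. So the average tends to the mean of $G(\cdot)(\ell)$, which is fixed by $\rho(\mathbf{G}(\Z))$. By strong approximation, it is fixed by $\rho(\mathbf{G}(\hat\Z))$. \hfill$\Box$

\section{Cup products at CM points}

Fix $c\in H^1_c(\Z_T,V^*)$. By Artin--Verdier duality \cite[II]{Mi}, $c$ is a linear form on $H^2(\Z_T,V(1))$. This space does not change when $T$ is enlarged, since $H^*(\mathbb{F}_q,V)=0$ for $q\notin T$. For a number field $H$ and $\omega\in H^2(H,V(1))$, put
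$$\langle\omega\rangle=[H:\Q]^{-1}c(\Cor_{H/\Q}\omega)\in\bQ_p=\C.$$
This is unchanged by extension of $H$ and by Galois conjugation. Let $P$, $a$, $b$ be as in Section 2.

\begin{prop}\label{cup}
Let $\ba\in\cA$ and $\bb\in\cB$. If $j=0$, assume that $z\ba=\nu\ba$ for some $z\in\hat\cO^*$ of norm $1$ and some $\nu\neq1$. Then
$$\langle a(\ba)\cup b(\bb)\rangle=0.$$
\end{prop}

\noindent{\it Proof.}
By linearity we may assume that $\bb$ has a central character and that $b(\bb)$ lies in an $\eta$-eigenspace. Choose a common level $M$. For $P_1,P_2\in Y(M)(\bQ)$ and a homomorphism $x:A_1\to A_2$ with dual $\hat x$, put
$$\Phi(P_1,P_2,x)=\langle\ba(P_1)\cup\hat x_*\bb(P_2)\rangle.$$
This is a homogeneous polynomial of degree $j$ in $x$. It is invariant under Galois conjugation of the triple.

\medskip
{\it A linear form on a Picard group.}
Let $Y'$ be a connected component of the curve classifying triples $(P_1,P_2,x')$ with $x'$ an isogeny of given degree. We claim that $\Phi$, extended linearly to divisors on $Y'_{\bQ}$, kills principal divisors.

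Indeed, $\ba$ has coefficients in an extension by zero. So the cup product extends to a class $\omega\in H^2(X'_H,V(1))$ on the compactification, over some number field $H$, and $\omega$ vanishes at the cusps. For a non-constant $g:X'\to\mathbb{P}^1$, we may enlarge $H$ and form
$$g_*\omega\in H^2(\mathbb{P}^1_H,V(1))=H^2(H,V(1)).$$
The equality holds because $H^0(H,V)=0$. The values of $g_*\omega$ at $0$ and $\infty$ thus agree, which is the claim.

\medskip
{\it The generating series.}
Fix two components of $Y(M)(\C)$. Uniformize each by $\bH$, viewed as the set of positively oriented complex structures on $\R^2/\Z^2$. Homomorphisms are then integer matrices. The lattice $\Lambda=M\cdot M_2(\Z)$ with quadratic form $\det/M$ is even of signature $(2,2)$, and its dual is $\Lambda^\vee=M_2(\Z)$. Let $\rho$ be the Weil representation of $Sp_4(\Z)$ on $\C[(\Lambda^\vee/\Lambda)^2]$. Define
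$$C(Q)(u,v)=\sum\Phi(P_1,P_2,ux+vx')\,[x,x'].$$
The sum is over the finitely many isomorphism classes of quadruples $(P_1,P_2,x,x')$ on the chosen components with $\deg(ux+vx')=MQ(u,v)$. Equivalently, it is over the $\G(M)^2$-orbits of pairs in $\Lambda^\vee$ with Gram form $Q$. Such a pair determines the two complex structures, and both are CM points.

Assumption (a) of Section 3 is immediate, since $\rho(\bm(U))[\mu]=[\mu U^{-1}]$ and $\rho(\bn(B))[\mu]=\be(\tr Q_\mu B)[\mu]$.

For (b) we follow \cite{Zh}, and use Borcherds' theorem \cite{Bo}, completed by \cite{Mc}. It says that for an even lattice of signature $(1,2)$, the generating series of Heegner divisors, with constant term a multiple of the Hodge class, is a modular form of weight $3/2$ for the Weil representation, with values in the complexified Picard group of the open curve.

Split $\phi_n$ according to the finitely many orbits of $x'$. Each orbit gives a curve $Y'$ as above, uniformized by $x'^\perp$, on which the Hodge class is torsion. Decompose $x$ along $x'^\perp\oplus\Q x'$. The value $\Phi(P_1,P_2,x')$ depends only on the Heegner point defined by the first component. So the contribution of the orbit is obtained by multiplying two series:
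\begin{itemize}
\item the image of Borcherds' series for $\Lambda\cap x'^\perp$ under our linear form on the Picard group;
\item the Jacobi theta series of $\Lambda\cap\Q x'$, of weight $1/2$ and index $n$.
\end{itemize}
One then applies the usual intertwining map from the Weil representation of the sum of these two lattices to that of $\Lambda$. This gives convergence and the law of weight $2$ under $SL_2(\Z)$. The remaining generators of the stabilizer of $e_2$ are covered by (a). Thus (b) holds.

Now sum over all pairs of components. Write $\bar\varepsilon=u_0+v_0\varpi$ for the idempotent conjugate to $\varepsilon$, and $\varpi_M$ for the matrix of $\varpi$ on $A[M]$ in the basis $\alpha$. Put
$$D_n=\sum\Phi(P_1,P_2,u_0x+v_0x').$$
The sum is over quadruples with $\deg(ux+vx')=nQ_0(u,v)$ for which the matrices of $x,x'$ with respect to the level structures are $1,\varpi_M$. We claim that
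\begin{equation}\label{zero}
\lim_{y\to0^+}y^{j+2}\sum_nD_ne^{-ny}=0.
\end{equation}
For $j>0$ this follows from Proposition \ref{growth}, as $j+2>2+j/2$. For $j=0$, the proposition says that the limit exists, and that it is unchanged when the matrices $1,\varpi_M$ are replaced by $z,z\varpi_M$. That replacement amounts to translating $\ba$ by $z$, so it multiplies every $D_n$ by $\nu\neq1$. This proves (\ref{zero}).

\medskip
{\it The Euler product.}
In each quadruple $n$ is prime to $M$, and $\varpi\mapsto x^{-1}x'$ embeds $F$ in $\operatorname{End}(A_1)\otimes\Q$. Call the quadruple normalized if $F$ acts on the Lie algebra of $A_1$ as it does on that of $A$. Complex conjugation exchanges the normalized quadruples with the others, so $D_n$ is twice the sum over normalized ones.

Use $x$ to view the homology lattices as $\Lambda_1\subset\Lambda_2$, in a line over $F$. The integrality of $x'$ says that $\cO\Lambda_1\subset\Lambda_2$. The dual of $xw$, for $w\in F$, is $n\bar wx^{-1}$. Hence the summand in $D_n$ is $n^j$ times the pairing of the $\varepsilon$-components of $\ba(P_1)$ and $\bb(P_2)$.

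For any lattices $\Lambda_1\subset\Lambda_2$ we have
$$\sum_{\Lambda_1\subset\Lambda_0\subset\mathfrak{d}^{-1}\Lambda_0\subset\Lambda_2}\mu(\mathfrak{d})=
\begin{cases}1&\text{if }\cO\Lambda_1\subset\Lambda_2,\\0&\text{otherwise,}\end{cases}$$
where $\Lambda_0$ runs over $\cO$-lattices and $\mathfrak{d}$ over integral ideals. Indeed, in the second case the sum is empty. In the first, the possible $\Lambda_0$ form a non-empty chain at each prime of $F$, and a chain has one more vertex than it has edges.

Insert this identity into $D_n$. The curve with lattice $\Lambda_0$ inherits a level structure in which $\varpi$ has matrix $\varpi_M$. Such points form a single $G_F$-orbit, of size $h$ say, containing the image of $P$, and they contribute equally. The sums over $\Lambda_1$ and $\Lambda_2$ are Hecke operators on $\ba$ and $\bb$. By (\ref{heckea}) and (\ref{heckeb}), we obtain
\begin{align*}
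\sum_nD_nn^{-s}=2h\,\langle a(\ba)\cup b(\bb)\rangle\,
&L^M(\bar f,s)\,\zeta^M(s-j-1)\,L^M(\omega_0,s)\\
&\times\prod_{\mathfrak{q}\nmid M}\big(1-\eta(t_{\mathfrak{q}})N\mathfrak{q}^{\,j-s}\big).
\end{align*}
The superscript $M$ omits the Euler factors at $M$. The Dirichlet character $\omega_0$ gives the eigenvalue of $q^j\sS_q$ on $\bb$, and $t_{\mathfrak{q}}$ is the inverse of a uniformizer at $\mathfrak{q}$, so that $|\eta(t_{\mathfrak{q}})|=N\mathfrak{q}^{-j/2}$.

At $s=j+2$ the zeta factor has a simple pole. The other three Euler products converge absolutely there and are non-zero. On the other hand, (\ref{zero}) and the Mellin transform give $(s-j-2)\sum D_nn^{-s}\to0$ as $s\to(j+2)^+$. Hence the cup product is zero. \hfill$\Box$

\section{Proof of the theorems}

Let $\psi$ be the $p$-adic character attached to a Hecke character of an imaginary quadratic field $F$ of infinity type $z\mapsto z^k$, with $k\geq1$. Then $\Ind\psi$ is the representation of a newform of weight $k+1$. The character $\psi$ is non-trivial on the decomposition group of every finite place $v$, so $H^2(F_v,\psi(1))=0$ by local duality. Thus Theorem \ref{van} in weight $k+1$ implies
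\begin{equation}\label{cm}
H^2(\cO[1/p\ff],\psi(1))=0
\end{equation}
whenever $\psi$ is unramified outside $p\ff$. Inverting further primes does not change this group, by weights. Taking $F=K$ and $\psi=\chi^{n-2}$, we see from Lemma \ref{red} that Theorem \ref{van} implies Theorem \ref{main}.

We prove Theorem \ref{van} by induction on $j$. A locally trivial class in $H^1(\G_T,V^*)$ is the image of some $c\in H^1_c(\Z_T,V^*)$. So it suffices to prove the following three claims.

\begin{claim}\label{ca}
There exist $F,P,\varepsilon$, an admissible $\psi$, and $\ba\in\cA$ with these properties.
\begin{itemize}
\item[(i)] $V|_{G_F}$ is irreducible.
\item[(ii)] $a(\ba)$ is a non-zero element of $H^1(F,V\otimes\psi^{-1})$.
\item[(iii)] For some prime $l\geq7$, different from $p$ and split in $F$, the group $(\cO\otimes\Z_l)^*=\Z_l^*\times\Z_l^*$ acts on $\ba$ by $(u,v)\mapsto\nu(u/v)$, where $\nu^4\neq1$.
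\end{itemize}
\end{claim}

\begin{claim}\label{cb}
For these data there is $\bb\in\cB$ such that $b(\bb)$ is a non-zero element of $H^1(F,\psi(1))$.
\end{claim}

\begin{claim}\label{cc}
The image of $c$ in $H^1(\G_T,V^*)$ is zero.
\end{claim}

Below, $\mathfrak{o}$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, and $V_0$ is a stable $\mathfrak{o}$-lattice in $V$.

\medskip
\noindent{\it Proof of Claim \ref{ca}.}
Choose $l\geq7$ outside $T$, and inert in the CM field of $f$ if there is one. Any $F$ in which $l$ splits then satisfies (i). Choose a character $\nu$ of $\mathbb{F}_l^*$ with $\nu^4\neq1$. The Kirillov model at $l$ provides a non-zero $\ba\in\cA$ on which $\operatorname{diag}(u,v)\in GL_2(\Z_l)$ acts by $\nu(u/v)$.

After scaling, $\ba$ is represented by an integral cocycle on the fundamental group $\pi_1$ of some $Y(M)_{\Z[1/N]}$. Take the base point $(A_0,\alpha_0)$ on a geometric component where $\ba$ is non-zero. We view the values of the cocycle as $V_0$-valued polynomials on $T_pA_0$.

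The geometric fundamental group has open image in $SL(T_pA_0)\times SL(T_lA_0)$. This image has no $H^1$ with coefficients in $\bS^*$, by Lazard's theorem and Whitehead's lemma. Hence some $h$ in the kernel has $\ba(h)\neq0$. Choose a basis $x_1,x_2$ of $T_pA_0$ with $\ba(h)(x_1)\neq0$, and a basis of $T_lA_0$ compatible with $\alpha_0$. Let $g_0$ be a geometric element that is diagonal of infinite order in both bases.

Given $m$, take $n$ large. By the Chebotarev theorem for arithmetic schemes, there is a Frobenius element $g\in\pi_1$ as close as we like to $hg_0^{n!}$. We can therefore arrange the following.
\begin{itemize}
\item $g$ acts trivially on $V_0/p^m$ and $A_0[p^m]$, and $\ba(g)\equiv\ba(h)\bmod p^m$.
\item On both Tate modules, $g$ is diagonal in bases congruent to the chosen ones modulo $p^mM$, and the ratio of its eigenvalues is not a root of unity.
\end{itemize}
The corresponding closed point is ordinary. Its canonical lift is a point $P$ with complex multiplication by an order in a field $F$. It is defined over an abelian extension $H$ of $F$ having a prime with Frobenius $g$. The eigenlines of $g$ are those of $F$. Thus $l$ splits in $F$, the order is maximal at $l$, and (iii) holds.

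Let $\varepsilon$ belong to the eigenline near $x_1$. The integral class underlying $a(\ba)$ takes the value $\ba(h)(x_1)$ modulo $p^m$ at $g$. If that class is torsion, it is killed by the exponent of $H^0(F^{ab},V_0\otimes\Q_p/\Z_p)$, because the torsion points of $P$ are defined over $F^{ab}$.

This exponent is bounded independently of $F$. Indeed, the image of $\G$ in $GL(V)$ has finitely many open subgroups of index at most two, and when such a subgroup acts irreducibly, its commutator subgroup has no invariants in $V$. Taking $m$ large, we conclude that $a(\ba)\neq0$.

Finally, change $P$ by an isogeny prime to $l$ to make the order maximal, and translate $\ba$ accordingly. Then replace $\ba$ by a combination of its $\hat F^*$-translates that isolates a non-zero eigencomponent of $a(\ba)$. These operations preserve (iii). \hfill$\Box$

\medskip
\noindent{\it Proof of Claim \ref{cb}.}
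It suffices to find an element of $b(\cB)$ with non-zero $\psi$-component. Write $F(\ff)$ for the ray class field modulo $\ff$, and $\sigma_{\mathfrak{a}}$ for the arithmetic Artin symbol.

If $j=0$, then $\psi$ has finite order, and its conductor $\ff$ is divisible by $l$. Let $t$ generate $A[\ff]$. By Kronecker's limit formula \cite[(15.5.1)]{Ka},
$$\sum_{\sigma\in\Gal(F(\ff)/F)}\psi(\sigma)\log|\sigma\theta_d(t)|$$
is a non-zero multiple of $(d^2-\psi(\sigma_d)^{-1})L'(\psi,0)$, and so is non-zero. Hence $\bb(A,t)$ has non-zero $\psi$-component.

Let $j\geq1$, and let $\ff$ be the prime-to-$p$ conductor of $\psi$. By induction, (\ref{cm}) holds for $\psi$. Write $\psi$ as the product of a finite-order character $\xi$ and a character of the $\Z_p^2$-extension of $F$. Let $H^i_\infty$ be the Iwasawa cohomology of $\xi(1)$ in that extension, with $p\ff$ inverted.

The elliptic units of conductors $p^n\ff$ give classes ${}_{\mathfrak{a}}\zeta\in H^1_\infty$, for ideals $\mathfrak{a}$ prime to $6p\ff$. They satisfy
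$$(N\mathfrak{a}-\sigma_{\mathfrak{a}})\,{}_{\mathfrak{b}}\zeta=(N\mathfrak{b}-\sigma_{\mathfrak{b}})\,{}_{\mathfrak{a}}\zeta,$$
where the Artin symbols act on the units before twisting. Let $\mathcal{Z}$ be their span. We use Rubin's main conjecture, as proved for all $p$ and $\xi$ by Johnson-Leung and Kings \cite[\S5]{JK}: the modules $H^1_\infty/\mathcal{Z}$ and $H^2_\infty$ are torsion and have the same characteristic ideal. We need this only after inverting $p$.

Localize at the prime of the Iwasawa algebra corresponding to $\psi$. The fibre of the Iwasawa cohomology complex there is $R\G(\cO[1/p\ff],\psi(1))$. By (\ref{cm}) and the Euler characteristic formula, this is a line in degree one. So, locally, $H^2_\infty=0$, and $H^1_\infty$ is free of rank one with that line as its fibre.

The element $d^2-\sigma_d$ specializes to $d^2-\psi(\sigma_d)^{-1}$, which is non-zero since $|\psi(\sigma_d)|=d^j$. Hence ${}_d\zeta$ generates $\mathcal{Z}$ locally. The main conjecture now says that ${}_d\zeta$ is a local basis of $H^1_\infty$. In particular its specialization is non-zero.

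Let $t$ generate $A[p^k\ff]$, with $k$ large. The solutions of $p^nu=t$ form one Galois orbit over $F(p^k\ff)$, and the $\theta_d(u)^{-1}$ are the elliptic units defining ${}_d\zeta$. For a compatible sequence of solutions, the points $Mu$ form a generator of $V_pA$ over $F\otimes\Q_p$. Thus the specialization of ${}_d\zeta$ is, up to a non-zero constant, the corestriction to $F$ of the $\varepsilon$-component of $\bb(A,t)$. This is a multiple of its $\psi$-component. \hfill$\Box$

\medskip
\noindent{\it Proof of Claim \ref{cc}.}
Write $a=a(\ba)$ and $b=b(\bb)$. Choose the level $M$ so large that over $H=F(M)$, where $P$ defines a point of $Y(M)$, the Galois action on $\bL$ is $\psi$. Enlarge $T$ so that $H$ is unramified outside $T$ and the classes are defined on $Y(M)_{\Z_T}$. Put
$$V_1=V_0\otimes\psi^{-1},\qquad V_2=\mathfrak{o}(\psi)(1).$$
Scale $\ba,\bb,c$ so that they and their $\varepsilon$-components are integral, and so that $a,b$ come from integral cocycles on $G_F$. The groups $H^1(H,V_i)$ have finite torsion. After one more fixed scaling, the Hecke relations therefore hold in them integrally.

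Let $\iota$ be complex conjugation and fix $m$. Let $q\notin T$ be an odd prime with a Frobenius $\varphi$ that acts as $\iota$ on $H(\mu_{2p^m})$ and on $V_0/p^m$. Then $q\equiv-1$ modulo $M$ and modulo $2p^m$, and $a_q=a_q(f)\equiv0\bmod p^m$. The prime $q$ is inert in $F$, and $q\cO$ splits completely in $H$. At a prime $w$ above it, the Frobenius endomorphism of $A$ is a generator of $q\cO$ congruent to $1$ modulo $M$, hence equals $-q$. Put
$$\lambda=\psi(\varphi^2)=(-q)^j.$$
Then $\det(\varphi|V)=q\lambda$, and $\varphi^2$ acts trivially on each $V_i/p^m$.

Let $C\subset A$ have order $q$. The field $H'=H(C)$ is abelian over $F$. It is cyclic of degree $q+1$ over $H$, with group $G=\langle\sigma\rangle$, and it is totally ramified at each $w\mid q$. Let $a',b'$ be the $\varepsilon$-components of the values of $\ba,\bb$ at $(A/C,\alpha)$. These are classes over the $T$-integers of $H'$. The curve $A$ is supersingular at $w$, so $A\to A/C$ reduces to Frobenius. From (\ref{heckea}), (\ref{heckeb}) and (\ref{cong}) we get
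\begin{equation}\label{es}
\Cor a'=a_qa,\quad \Cor b'=(q+\lambda^{-1})b,\quad a'_w=\varphi\,a_w,\quad b'_w=q\,b_w.
\end{equation}
The classes $\sigma^ia'$ and $b'$ are values at $P$ of $GL_2(\Q_q)$-translates of $\ba$ and $\bb$. By (iii), Proposition \ref{cup} applies to these translates, and gives
\begin{equation}\label{orth}
\langle\sigma^ia'\cup b'\rangle=0\qquad\text{for all }i.
\end{equation}

{\it The derivative of $a'$.}
By Shapiro's lemma, represent $a'$ by a cocycle $\tilde a$ over $H$ with values in $V_1[G]$. We may choose it so that its augmentation is exactly the cocycle $a_qa$. Map $\mathfrak{o}[G]$ to $(\mathfrak{o}/p^m)[\delta]/(\delta^2)$ by $\sigma\mapsto1+\delta$. Then $\tilde a$ becomes $\delta\kappa$, where $\kappa$ is a cocycle in $V_1/p^m$, unramified outside $T$ and $q$. Its class restricts over $H'$ to $\sum_{i=0}^qi\sigma^ia'$.

By (\ref{es}), on the decomposition group of $w$ the cocycle $\tilde a$ is the sum of the coboundary of some $v\in V_1[G]$ and the unramified cocycle sending $\varphi^2$ to $\varphi a(\varphi^2)\otimes\sum_i\sigma^i$. Let $\bar v$ be the augmentation of $v$. Evaluating at $\varphi^2$ and augmenting gives
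$$(\lambda^{-1}\varphi^2-1)\bar v=\big(a_q-(q+1)\varphi\big)a(\varphi^2),$$
where $\varphi$ acts on $V_0$. Now $a_q=\varphi+q\lambda\varphi^{-1}$, and $\lambda^{-1}\varphi^2-1$ is injective by weights. So for an inertia element $\tilde\sigma$ at $w$ lifting $\sigma$,
\begin{equation}\label{sing}
\kappa(\tilde\sigma)=\bar v=-q\lambda\,\varphi^{-1}a(\varphi^2)\pmod{p^m}.
\end{equation}

{\it The reciprocity law.}
Put $b''=b'-qb$. By (\ref{es}) it vanishes at every $w\mid q$. Since $H^0(\mathbb{F}_{q^2},V_2)=0$, it lifts uniquely to cohomology with coefficients in $V_2$ extended by zero across these primes. Its corestriction is $-\lambda^{-1}(q^2\lambda-1)b$. At $w$, the cocycle $(q^2\lambda-1)b$ is the coboundary of $b(\varphi^2)$. Modulo $p^m$ the cocycle is zero, and only these trivializations remain. Thus $\Cor b''$ modulo $p^m$ is, up to a unit, the boundary of
$$(b(\varphi^2))_w\in\bigoplus_{w\mid q}H^0(H_w,V_2/p^m).$$

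Pair $\sum_i i\sigma^ia'$ with $b''\cup c$ by Artin--Verdier duality over $H'$. The part coming from $b'$ is zero by (\ref{orth}). The part coming from $b$ is divisible by $a_q$, by the projection formula. So the result is zero modulo $p^m$.

On the other hand, after inverting $q$, the projection formula identifies this pairing modulo $p^m$ with the pairing of $\kappa$ and the compactly supported class $\Cor b''\cup c$. On boundary classes, the Artin--Verdier pairing is the sum of the local Tate pairings. Therefore
$$\sum_{w\mid q}\operatorname{inv}_w\big(\kappa\cup b(\varphi^2)\cup c\big)=0\quad\text{in }\mathfrak{o}/p^m,$$
where each term uses the Frobenius belonging to $w$.

Since $c$ is unramified at $w$, the term at $w$ is a unit times $(\kappa(\tilde\sigma),c(\varphi^2))\,b(\varphi^2)$. The terms are all equal. Indeed, $G_F$ permutes the $w$ transitively, the classes $a,b,c$ are defined over $F$, and conjugation by $G_F$ fixes $\sigma$. By (\ref{sing}) we conclude that
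\begin{equation}\label{rec}
[H:F]\,\big(\varphi^{-1}a(\varphi^2),c(\varphi^2)\big)\,b(\varphi^2)\equiv0\pmod{p^m}.
\end{equation}

{\it Varying $q$.}
Let $\Omega$ be the compositum of $H(\mu_{p^\infty})$ and the fields cut out by $V$ and $\Ind\psi$. For $h\in G_\Omega$, let $\varphi$ tend to $\iota h$ in $\G_T$, as Chebotarev's theorem permits, and let $m\to\infty$. Then (\ref{rec}) becomes
\begin{equation}\label{triple}
\big(a(h)+a(\iota h\iota),\,(1+\iota)c(h)\big)\cdot\big(b(h)+b(\iota h\iota)\big)=0.
\end{equation}
The space $(1+\iota)V^*$ is a line. So the left side is a product of three homomorphisms $G_\Omega\to\bQ_p$, and one of them must vanish identically.

By (iii), $(\psi/\psi^\iota)^2\neq1$. Together with (i), this shows that
$$\Ind(V\otimes\psi^{-1}),\qquad \Ind\psi(1),\qquad V^*$$
are irreducible representations of $\G$. Each has non-zero weight, and the Lie algebra of $\Gal(\Omega/\Q)$ is reductive. By Lazard's theorem, $H^1(\Gal(\Omega/\Q),\cdot)$ vanishes on all three. A non-zero class in any of them therefore restricts to a non-zero equivariant homomorphism on $G_\Omega$, and its values span the representation.

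For $a$ and $b$, these homomorphisms are $h\mapsto(a(h),a(\iota h\iota))$ and $h\mapsto(b(h),b(\iota h\iota))$. By Claims \ref{ca} and \ref{cb}, the factors of (\ref{triple}) coming from $a$ and $b$ are thus non-zero. Hence $(1+\iota)c(h)=0$ for all $h$. The values of $c$ on $G_\Omega$ do not span $V^*$, so the class of $c$ in $H^1(\G_T,V^*)$ is zero. \hfill$\Box$

\end{document}
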